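\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\tk}{\mathsf{TK}}
\newcommand{\cP}{\mathcal{P}}

\title{The exact minimum degree forcing a proper balanced subdivision\\ of a large clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thomassen conjectured that large minimum degree forces a balanced subdivision of $K_t$, that is, a subdivision whose paths all have the same length. Liu and Montgomery proved this, and the degree required is known to have order $t^2$.

We show that, for large $t$, minimum degree $\binom{t+1}{2}-1$ forces a balanced subdivision of $K_t$ with paths of length at least two. This is best possible. If $K_t$ itself is also accepted, the threshold is $t^2/2+o(t)$. Both statements fail for average degree, but our method shows that average degree $d$ forces a balanced subdivision of a clique of order $(\sqrt2-o(1))\sqrt d$, where the constant is optimal.
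\end{abstract}

\section{Introduction}

A \emph{subdivision} of $K_t$ consists of $t$ \emph{core} vertices and internally disjoint paths joining every two of them. Mader \cite{Mad67} proved that large average degree forces such a subdivision. Bollob\'as and Thomason \cite{BT} and Koml\'os and Szemer\'edi \cite{KS} showed that the degree needed has order $t^2$. See \cite{Mon} for a recent survey.

If all the paths have length $\ell$, the subdivision is \emph{balanced} and is denoted by $\tk_t^{(\ell)}$. We call it \emph{proper} if $\ell\ge2$, and an \emph{even $\tk_t$} if $\ell$ is even. Thomassen \cite{Tho} conjectured that large minimum degree forces a balanced subdivision of $K_t$, and Liu and Montgomery \cite{LM2} proved it. Wang \cite{Wang} showed that average degree $d$ forces a balanced subdivision of a clique of order $\Omega(d^c)$ for every $c<1/2$. This was improved to $\Omega(\sqrt d)$, with an unspecified constant, by Gil Fern\'andez, Hyde, Liu, Pikhurko and Wu \cite{GHLPW} and by Luan, Tang, Wang and Yang \cite{LTWY}. Kim, Liu, Tang, Wang, Yang and Yang \cite{KLTWYY} extended that bound from cliques to arbitrary graphs.

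In this paper we ask for the threshold itself. A proper balanced subdivision of $K_t$ has at least $\binom{t+1}2$ vertices. The complete graph with one vertex fewer therefore shows that minimum degree $\binom{t+1}2-2$ does not force one. We prove that no graph does better.

\begin{theorem}\label{thm:main}
For all sufficiently large $t$, every graph with minimum degree at least $\binom{t+1}2-1$ contains a $\tk_t^{(\ell)}$ for some even $\ell$.
\end{theorem}

If $\ell=1$ is allowed, the complete graph is no longer an obstruction. In its place take the balanced complete $(t-1)$-partite graph on $\binom{t+1}2-1$ vertices. It has no balanced subdivision of $K_t$ and has minimum degree $\lfloor t^2/2\rfloor-2$. This example is optimal up to $o(t)$.

\begin{theorem}\label{thm:second}
For every $\delta>0$ and all sufficiently large $t$, every graph with minimum degree at least $t^2/2+\delta t$ contains a $\tk_t^{(\ell)}$ for some $\ell\ge1$.
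\end{theorem}

Slightly larger degrees allow much weaker hypotheses.

\begin{theorem}\label{thm:avg}
For every $\eps>0$ there is $C$ such that, for all sufficiently large $t$, a graph $G$ contains an even $\tk_t$ if either
\begin{enumerate}
\item[(i)] at least $\eps|G|$ vertices have degree at least $\binom{t+1}2+C$, or
\item[(ii)] $G$ has average degree at least $(1/2+\eps)t^2$.
\end{enumerate}
\end{theorem}

By (ii), the order $\Omega(d^c)$ in \cite{Wang} and the order $\Omega(\sqrt d)$ in \cite{GHLPW,LTWY} can be replaced by $(\sqrt2-o(1))\sqrt d$. The example above shows that $\sqrt2$ is optimal. One might hope that Theorems \ref{thm:main} and \ref{thm:second} hold with average degree in place of minimum degree. They do not.

\begin{prop}\label{prop:example}
For $t\ge4$ there is a graph with average degree at least $\binom{t+1}2-2+\lfloor t/2\rfloor/2$ and no proper balanced subdivision of $K_t$. There is also a graph with average degree at least $t^2/2+t/4-O(1)$ and no balanced subdivision of $K_t$.
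\end{prop}

We do not determine the lower order terms of the threshold for average degree, or the term $o(t)$ in Theorem \ref{thm:second}.

The usual passage to an expander loses a constant proportion of the degree, which we cannot afford. We instead find an expander in which most vertices keep all their neighbours. The price is that it has no minimum degree condition. We show that this expander has $O(t^2)$ vertices (Lemma \ref{lem:local}). This extends a phenomenon found in \cite{GHLPW} for expanders of large minimum degree; see also \cite{IKKL}. The proof uses the expanders of \cite{KS}, the adjusters of \cite{LM2}, and the protected balls and consecutive shortest paths of \cite{KS,LM1,Wang}. We then show that the expander consists mostly of nearly complete graphs, each sending a large matching into one small set. This last configuration contains a balanced subdivision, possibly with long paths.

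Section \ref{sec:pre} contains the tools. Dense graphs are treated in Section \ref{sec:dense}, sparse graphs in Section \ref{sec:sparse}, and the last configuration in Section \ref{sec:cliques}. The results above are deduced in Section \ref{sec:proof}.

\subsection{Notation}

Throughout, $q=\binom t2$, so that $\tk_t^{(2)}$ has $q+t=\binom{t+1}2$ vertices. We write $|G|$ for the order of $G$ and $d(v)$ for the degree of $v$. The set $N_G(X)$ consists of the vertices outside $X$ with a neighbour in $X$, and $B_G^r(X)$ of the vertices at distance at most $r$ from $X$. A vertex counts as a non-neighbour of itself. The notation $a\ll b$ means that $a$ is sufficiently small in terms of $b$. Logarithms are natural.

\section{Preliminaries}\label{sec:pre}

\subsection{Finding subdivisions}

We need one earlier theorem on balanced subdivisions.

\begin{lemma}[{\cite[Theorem 1.3]{LTWY}}]\label{lem:c4}
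There is $c>0$ such that, for all sufficiently large $d$, every $C_4$-free graph with average degree at least $d$ contains a balanced subdivision of a clique of order at least $cd$.
\end{lemma}

The next lemma is a standard form of dependent random choice; see \cite{AKS,FS}.

\begin{lemma}\label{lem:drc}
\begin{enumerate}
\item[(i)] Let $b\ge s\ge2$. Suppose a bipartite graph has classes $U$ and $V\ne\emptyset$, every vertex of $V$ has degree at least $b$, and $b^2|V|\ge s^2|U|^2$. Then it contains a $\tk_s^{(2)}$ with cores in $U$.
\item[(ii)] If $h\ge2r^3t^2$, every $r$-edge-colouring of $K_h$ has a monochromatic $\tk_t^{(2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that $b$ is an integer and that all degrees in $V$ equal $b$. Let $c(e)$ be the number of common neighbours of a pair $e\subseteq U$. Choose $x\in V$, and then an $s$-set $T\subseteq N(x)$, uniformly at random. Then
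\[
\mathbb E\sum_{e\subseteq T}\frac1{c(e)}\le\binom{|U|}2\frac{\binom s2}{|V|\binom b2}\le1 .
\]
Fix $T$ for which the sum is at most $1$. The $i$-th smallest of the numbers $c(e)$ is then at least $i$. So we can greedily give the pairs distinct common neighbours, in increasing order of $c(e)$.

(ii) Let $U$ consist of $\lfloor h/2\rfloor$ vertices. For some colour, at least $h/(2r)$ other vertices each send at least $|U|/r$ edges of that colour to $U$. Apply (i).
\end{proof}

\subsection{Koml\'os--Szemer\'edi expanders}

Given $0<\eps\le1/2$ and $d\ge1$, put
\[
\lambda(x)=\log(e+x/d),\qquad \rho(x)=\frac{\eps x}{100\lambda(x)^2}.
\]
Both functions are increasing. A graph $H$ is an \emph{$(\eps,d)$-expander} if $|N_H(Z)|\ge\rho(|Z|)$ whenever $d/2\le|Z|\le|H|/2$. The following is the argument of \cite{KS}, with the number of edges replaced by a general set function.

\begin{lemma}\label{lem:extract}
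Let $2\eps\le\beta\le1$ and $\phi(x)=(\beta-\eps/\lambda(x))x$. Let $H$ be a graph on $V$ and $f$ a function on the subsets of $V$. Suppose that $f(V)\ge\phi(|V|)$, that $f(X)<\phi(|X|)$ for all $\emptyset\ne X\subsetneq V$, and that
\[
f(V)\le f(Z\cup N_H(Z))+f(V\setminus Z)+|N_H(Z)|\quad\text{for all }Z\subseteq V .
\]
Then $H$ is an $(\eps,d)$-expander.
\end{lemma}

\begin{proof}
Let $n=|V|$. Suppose that $d/2\le z=|Z|\le n/2$ and $s=|N_H(Z)|<\rho(z)\le z/2$. Then
\[
\phi(n)<\phi(z+s)+\phi(n-z)+s\le\Big(\beta-\frac{\eps}{\lambda(3z/2)}\Big)z+\Big(\beta-\frac\eps{\lambda(n)}\Big)(n-z)+2s .
\]
Hence $2s>\eps z\,(1/\lambda(3z/2)-1/\lambda(2z))$. As $\lambda(2z)-\lambda(3z/2)\ge0.069$ and $\lambda(2z)\le1.7\lambda(z)$, we get $s>\rho(z)$, a contradiction.
\end{proof}

For an $n$-vertex $(\eps,d)$-expander we always write $m=\lceil\lambda(n)\rceil$. When $m$ is large, $de^m/3\le n\le de^m$.

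\begin{lemma}\label{lem:grow}
There is $c=c(\eps)>0$ such that the following holds with $\sigma_i=cd\exp(i^{1/4})$. Let $H$ be an $n$-vertex $(\eps,d)$-expander with $1/m\ll\eps$. Let $F,Y\subseteq V(H)$ be disjoint with $|Y|\ge d/2$, and put $Y_i=B^i_{H-F}(Y)$.
\begin{enumerate}
\item[(i)] If $|N_H(Y_i)\cap F|\le\sigma_i$ for all $0\le i<r$, then $|Y_r|\ge\min\{\sigma_r,n/2\}$.
\item[(ii)] If $|Y|\ge m^3|F|$, then $|Y_{m^5}|>n/2$.
\item[(iii)] If $|F|\le2dm^{11}$, $h\le m^{20}$ and $|D_1\cup\dots\cup D_h|\ge dm^{15}$, then $|B^{2m^5}_{H-F}(D_i\setminus F)|>n/2$ for some $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_0=d/2$ and $x_{i+1}=x_i+\rho(x_i)/2$. Then $2\lambda(x_i)\ge\log(2x_i/d)\ge \eps i/(400\lambda(x_i)^2)$, so $\lambda(x_i)^3\ge\eps i/800$. Since $\rho(x)=\Omega_\eps(de^{\lambda(x)/2})$ for $x\ge d/2$, we can choose $c$ so that $\sigma_i\le\rho(x_i)/2$ for all $i$.

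If $x_i\le|Y_i|\le n/2$ and $|N_H(Y_i)\cap F|\le\rho(|Y_i|)/2$, then $|Y_{i+1}|\ge x_{i+1}$. This gives (i). It also gives (ii), because there $|F|\le|Y_i|/m^3\le\rho(|Y_i|)/2$, and $\sigma_{m^5}>n$.

For (iii), apply (ii) to $\bigcup_iD_i\setminus F$. For some $i$ we get $|B^{m^5}_{H-F}(D_i\setminus F)|\ge n/(2h)\ge2dm^{14}$. Now apply (ii) to this ball.
\end{proof}

\section{Constructing balanced clique subdivisions in dense graphs}\label{sec:dense}

This section concerns graphs with $O(q)$ vertices, and its goal is the following two lemmas. The first gives an approximate structure, and the second supplies the exact count.

\begin{lemma}\label{lem:structure}
Let $1/t\ll\eta,1/K\le1/2$. Let $G$ have at most $Kq$ vertices and no $\tk_t^{(2)}$, and let $U$ be a set of vertices of degree at least $q$. Then there are $k\le2K$, pairwise disjoint nonempty sets $A_1,\dots,A_k\subseteq U$ covering all but at most $\eta q$ vertices of $U$, and pairwise disjoint sets $Y_1,\dots,Y_k\subseteq V(G)$, such that
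\[
|A_i|\le(1+\eta)q,\qquad |Y_i|\ge(1-\eta)q,\qquad |N(v)\triangle Y_i|\le\eta q\ \text{ for all }v\in A_i .
\]
\end{lemma}

\begin{lemma}\label{lem:exact}
Let $1/t\ll\eta\ll\alpha,1/K\le1$. Let $G$ have at most $Kq$ vertices, and let $A,Y\subseteq V(G)$ satisfy $|A|\ge\alpha q$ and $|Y|\ge(1-\eta)q$. Suppose that $d(v)\ge q+1/\eta$ and $|N(v)\triangle Y|\le\eta q$ for all $v\in A$, and that no $\tk_t^{(2)}$ has all its cores in $A$.
\begin{enumerate}
\item[(i)] Fewer than $\alpha q$ vertices $v\in A$ satisfy $d(v)+|A\setminus N(v)|\ge q+t+1/\eta$.
\item[(ii)] Suppose also that $G$ has no $\tk_t^{(2)}$ and that $d(v)\ge q+t-1$ for all $v\in A$. Then all but at most $t$ vertices $v\in A$ can be given distinct neighbours $v^*$, so that no vertex of $G$ is adjacent to more than $2\alpha q$ of the vertices $v^*$.
\end{enumerate}
\end{lemma}

\subsection{The approximate structure}

We first find many vertices whose neighbourhoods almost fit into a set of size about $q$.

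\begin{lemma}\label{lem:twins}
Let $1/t\ll1/M\ll\eta,1/K\le1/2$. Suppose a bipartite graph with classes $U,V$, where $|U|\ge Mt$ and $|V|\le Kq$, has no $\tk_t^{(2)}$ with cores in $U$. Then there are $U'\subseteq U$ and $Y\subseteq V$ with $|U'|\ge t$, $|Y|\le(1+\eta)q$, and $|N(u)\setminus Y|\le\eta q$ for all $u\in U'$.
\end{lemma}

\begin{proof}
Let $\theta=\eta/K$ and $1/M\ll\kappa\ll\zeta\ll\theta$. Among the pairs $(U',Y)$ with $|N(u)\setminus Y|\le\theta|V\setminus Y|$ for all $u\in U'$, choose one maximising $|U'|\kappa^{|Y|/(\zeta q)}$. Comparison with $(U,V)$ gives $|U'|\ge\kappa^{K/\zeta}|U|\ge4t/\theta$. Comparison with the pairs $(U'',Y\setminus Z)$ gives the following.
\begin{itemize}
\item[$(*)$] If $Z\subseteq Y$ and $|Z|\ge\zeta q$, then all but at most $\kappa|U'|$ vertices of $U'$ have more than $\theta|Z|$ neighbours in $Z$.
\end{itemize}
It remains to bound $|Y|$. Suppose that $|Y|>(1+\eta)q$. Partition $Y$ into $Y_0,Y_1$ with $|Y_0|\ge\theta q/3$ and $|Y_1|\ge q+\theta q/3$.

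For a pair $e\subseteq U'$, let $c(e)$ count its common neighbours in $Y_0$. Call $e$ \emph{poor} if $c(e)\le\theta^2|Y_0|$. Two applications of $(*)$ show that at most $\kappa|U'|^2$ pairs are poor. Also by $(*)$, the set $Y_0'$ of vertices in $Y_0$ with at least $\theta|U'|/2$ neighbours in $U'$ has size at least $\theta|Y_0|/3$. Choose $x\in Y_0'$ uniformly, and then a uniformly random sequence $T$ of $t$ distinct vertices of $N(x)\cap U'$. Then
\[
\mathbb E\sum_{\text{poor }e\subseteq T}\frac1{c(e)}\le\frac{\kappa|U'|^2}{|Y_0'|}\Big(\frac{2t}{\theta|U'|}\Big)^2\le\frac14 .
\]
So with probability at least $3/4$ the sum is at most $1$. Put $\xi=\theta^3/7$, so that $\xi t^2\le\theta^2|Y_0|$. Working greedily in increasing order of $c(e)$, we then have:
\begin{itemize}
\item[(a)] any set of at most $\xi t^2$ pairs in $T$ can be given distinct common neighbours in $Y_0$.
\end{itemize}
Let $b=\lceil\theta^{-1}\log(K/\zeta)\rceil$. We claim that, with probability at least $3/4$,
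\begin{itemize}
\item[(b)] any set of at least $\xi t$ vertices of $T$ contains at most $b$ vertices whose neighbourhoods together cover all but fewer than $\zeta q$ vertices of $Y$.
\end{itemize}
Fix $x$ and a set of $\lceil\xi t\rceil$ positions, and expose the vertices in these positions one by one. Start with $Z=Y$. While $|Z|\ge\zeta q$, select the exposed vertex if it has more than $\theta|Z|$ neighbours in $Z$, and delete these neighbours from $Z$. At most $b$ selections bring $|Z|$ below $\zeta q$. Until then, by $(*)$, each exposure fails to be a selection with conditional probability at most $4\kappa/\theta$. A union bound shows that (b) fails with probability at most $4^t(4\kappa/\theta)^{\xi t-b}<1/4$.

Fix $T$ satisfying (a) and (b). Give a maximal set of pairs of $T$ distinct common neighbours in $Y_1$. Let $Z$ be the unused part of $Y_1$, so $|Z|\ge\theta q/3$, and let $J$ be the graph of remaining pairs. Suppose that $e(J)>\xi t^2$. Then at least $\xi t$ vertices have degree at least $\xi t$ in $J$. By (b), one of them, say $u$, has at least $(\theta/3-\zeta)q/b\ge\zeta q$ neighbours in $Z$. By (b) again, some neighbour of $u$ in $J$ is adjacent to one of these, contrary to maximality. So $e(J)\le\xi t^2$, and (a) completes a $\tk_t^{(2)}$, a contradiction.
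\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:structure}]
Let $1/t\ll\eta_2\ll\eta_1\ll\eta,1/K$. As long as possible, take $\lfloor\eta_2q\rfloor$ uncovered vertices of $U$ and apply Lemma \ref{lem:twins}, with $\eta_2$, to the edges between them and the rest of $G$. We obtain disjoint sets $U_a$, each of size at least $t$, covering all but at most $\eta_2q$ vertices of $U$. We also obtain sets $Z_a$ with $|Z_a|\le(1+\eta_2)q$ and $|N(u)\setminus Z_a|\le2\eta_2q$ for $u\in U_a$. Since $d(u)\ge q$, it follows that $|Z_a|\ge(1-2\eta_2)q$ and $|Z_a\setminus N(u)|\le3\eta_2q$.

We claim that for all $a,b$, one of $Z_a\cap Z_b$ and $Z_b\setminus Z_a$ has size at most $\eta_1q$. If not, take $s=\lceil\eta_1t/10\rceil$ cores in $U_b$ and $t-s$ in $U_a$. Greedily subdivide the pairs inside $U_b$ using $Z_b\setminus Z_a$, and the mixed pairs using $Z_a\cap Z_b$. This is possible as there are at most $st\le\eta_1q/4$ such pairs. Each pair inside $U_a$ has at least $(1-5\eta_2)q>q+t-\binom s2$ common neighbours in $Z_a$. So these pairs can be subdivided greedily as well, a contradiction.

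Let $Z_1,\dots,Z_k$ be a maximal subfamily with pairwise intersections of size at most $\eta_1q$. Since $|G|\le Kq$, we have $k\le2K$. By the claim, each $b$ can be assigned to some $i\le k$ with $|Z_b\triangle Z_i|\le2\eta_1q$, where $i$ is assigned to itself. Let $A_i$ be the union of the sets $U_b$ assigned to $i$, and let $Y_i=Z_i\setminus\bigcup_{j\le k,\,j\ne i}Z_j$. Then $|Y_i|\ge(1-\eta)q$, and $|N(v)\triangle Y_i|\le5K\eta_1q$ for $v\in A_i$.

At most $5K^2\eta_1q^2$ pairs in $A_i\times Y_i$ are non-adjacent. So some $t$ vertices of $Y_i$ have at most $\eta q/4$ non-neighbours each in $A_i$. If $|A_i|>(1+\eta)q$, any two of them have at least $q+t$ common neighbours, which gives a $\tk_t^{(2)}$.
\end{proof}

\subsection{The exact count}

\begin{proof}[Proof of Lemma \ref{lem:exact}]
Let $\eta\ll\theta\ll1/C\ll\alpha,1/K$, with $C$ an integer. Let $Y^+$ be the set of vertices with at least $\theta|A|$ neighbours in $A$. Counting edges and non-edges at $A$ gives $|Y^+\setminus Y|\le\eta q/\theta$ and $|Y\setminus Y^+|\le2\eta q$.

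Either $A\cap Y^+=\emptyset$ or $A\subseteq Y^+$. Indeed, if $A$ meets $Y^+$, then $|A\cap Y|\ge\theta|A|/2$. So some $y\in A\cap Y$ has at most $2\eta q/\theta$ non-neighbours in $A$, and then every $v\in A$ has at most $4\eta q/\theta$. Define
\[
k=\begin{cases}q-|Y^+|&\text{if }A\cap Y^+=\emptyset,\\ q+t-|Y^+|&\text{if }A\subseteq Y^+.\end{cases}
\]
Then $k\le4\eta q$. A \emph{cherry system} on $T_0\subseteq A$ is a set of paths of length two with ends in $T_0$, such that the pairs of ends are distinct, and the middle vertices are distinct and lie outside $T_0\cup Y^+$.

\begin{claim}\label{cl:complete}
No set $T_0\subseteq A$ with $|T_0|\le t/2$ carries a cherry system of size at least $k$. In particular, $k\ge1$.
\end{claim}

Suppose otherwise, and keep exactly $\max\{k,0\}$ of the paths. Extend $T_0$ to a $t$-set $T$ by adding random vertices of $A$ that are not middle vertices. By Chernoff's bound, we may assume that every vertex of $Y^+$ has at least $\theta t/4$ neighbours in $T$.

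Match the remaining pairs of $T$ to common neighbours in $Y^+\setminus T$, as follows. There are at most $|Y^+\setminus T|$ such pairs. Each pair is joined to all but at most $4\eta q/\theta$ vertices of $Y^+\setminus T$. Each vertex is joined to at least $\theta^2q/20>4\eta q/\theta$ of the pairs. A set of pairs violating Hall's condition would thus omit fewer than $4\eta q/\theta$ pairs, and so would have all of $Y^+\setminus T$ as its neighbourhood. Hence the matching exists. It gives a $\tk_t^{(2)}$ with cores in $A$, and this contradiction proves the claim.

\begin{claim}\label{cl:out}
Let $j=\max\{k,\lceil1/\eta\rceil\}$. Fewer than $\alpha q$ vertices of $A$ have at least $j$ neighbours outside $Y^+$.
\end{claim}

Suppose otherwise. Choose $j$ such neighbours for each of these vertices, and take a random bipartition of $V(G)$. This yields a bipartite subgraph $F$, with classes $A_0\subseteq A$ and $O\subseteq V(G)\setminus Y^+$, and at least $\alpha jq/4$ edges. Its degrees are at most $j$ in $A_0$ and at most $\theta Kq$ in $O$.

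Let $s=\lceil\theta\sqrt j\rceil$, and take a maximal family of disjoint copies of $\tk_s^{(2)}$ in $F$ with cores in $A_0$. Any $\lceil j/\binom s2\rceil$ copies would give a cherry system of size at least $j$ on at most $8\sqrt j/\theta\le t/2$ vertices. So by Claim \ref{cl:complete} the family covers fewer than $j$ vertices of $O$ and at most $t/2$ vertices of $A_0$. Delete these vertices. The remaining graph $F_1$ has at least $\alpha jq/5$ edges, and no $\tk_s^{(2)}$ with cores in $A_0$.

Choose an edge-maximal family of pairwise edge-disjoint auxiliary graphs $J_x$, for $x\in O\cap V(F_1)$, where $J_x$ has vertex set $N_{F_1}(x)$ and maximum degree at most $C$. Call an edge $ux$ of $F_1$ \emph{saturated} if $u$ has degree $C$ in $J_x$.

Suppose that at least $\alpha jq/10$ edges are unsaturated. They contain a subgraph $F_2$ of minimum degree at least $b=\alpha j/(10K)$. Fix $u\in A_0\cap V(F_2)$. By maximality, every $v\ne u$ sharing a neighbour with $u$ in $F_2$ is adjacent to $u$ in some $J_x$. So $N_{F_2}(u)$ has at most $Cj+1$ neighbours in $F_2$. Since $b^3\ge s^2(Cj+1)^2$, Lemma \ref{lem:drc}(i) gives a $\tk_s^{(2)}$ with cores in $A_0$, a contradiction. Thus at least $\alpha jq/10$ edges are saturated, and $\sum_xe(J_x)\ge C\alpha jq/20$.

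Put each vertex of $A_0$ in $T_0$ independently with probability $\pi=t/(4Kq)$. Note that $1/(8K^2q)\le\pi^2\le1/q$ and $e(J_x)\le C\theta Kq$. By Bonferroni's inequality, $T_0$ contains an edge of $J_x$ with probability at least
\[
e(J_x)\pi^2\big(1-C\pi-e(J_x)\pi^2\big)\ge e(J_x)\pi^2/2 .
\]
The expected number of such $x$ is at least $C\alpha j/(320K^2)\ge2j$. This number never exceeds $Kq$, and $\mathbb P(|T_0|>t/2)\le e^{-t/12}$. So some $T_0$ of size at most $t/2$ carries a cherry system of size $j$. This contradicts Claim \ref{cl:complete} and proves Claim \ref{cl:out}.

\medskip
If $A\cap Y^+=\emptyset$, every $v\in A$ has at least $k+1/\eta$ neighbours outside $Y^+$, contrary to Claim \ref{cl:out}. So $A\subseteq Y^+$, and each $v\in A$ has at least
\[
d(v)+|A\setminus N(v)|-(q+t)+k
\]
neighbours outside $Y^+$. Now (i) follows from Claim \ref{cl:out}.

In (ii), the displayed number is at least $k$ for every $v\in A$, because $v\in A\setminus N(v)$. So Claim \ref{cl:out} gives $k<1/\eta$. Take a maximal family of disjoint paths of length two with ends in $A$ and middle vertex outside $Y^+$. By Claim \ref{cl:complete} it has at most $k-1$ members. Let $A^*$ be the set of vertices of $A$ on none of these paths. Every $v\in A^*$ has a neighbour $v^*\notin Y^+$ on none of the paths. By maximality, $v$ is the only neighbour of $v^*$ in $A^*$, so the vertices $v^*$ are distinct.

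Suppose that some $w$ is adjacent to more than $2\alpha q$ of them, and let $A'=\{v\in A^*\setminus\{w\}:v^*\in N(w)\}$. In $G-w$, the vertices of $A'$ have degree at least $q+t-2$, while $\tk_{t-1}^{(2)}$ has only $q$ vertices. So part (i), applied with $t-1$, $2K$ and $2\eta$, shows that $G-w$ has a $\tk_{t-1}^{(2)}$ with cores in $A'$. It uses no vertex $v^*$, since $v^*$ lies outside $A$ and has only one neighbour in $A^*$. Adding the path $wv^*v$ for each core $v$ gives a $\tk_t^{(2)}$, a contradiction.
\end{proof}

\section{Constructing balanced clique subdivisions in sparse graphs}\label{sec:sparse}

For $X\subseteq V(G)$, let $X^\circ=\{v\in X:N_G(v)\subseteq X\}$. In this section we prove the following reduction to graphs with $O(q)$ vertices. It loses nothing from the degrees of the vertices in $X^\circ$.

\begin{lemma}\label{lem:local}
Let $1/t\ll1/K\ll\eps$ and $2\eps\le\beta\le1$. Let $G$ have no even $\tk_t$. Let $w:V(G)\to[0,1]$ vanish on the vertices of degree less than $\eps t^2$, and suppose that $w(V(G))\ge\beta|G|$. Then there is a nonempty set $X\subseteq V(G)$ with $|X|\le Kq$ and $w(X^\circ)\ge(\beta-\eps)|X|$.
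\end{lemma}

Put $d=\lfloor\eps^2t^2/100\rfloor$, and let $\phi$ be as in Lemma \ref{lem:extract}. Choose a minimal nonempty set $X$ with $w(X^\circ)\ge\phi(|X|)$, and let $H=G[X]$ and $n=|X|$. For $Z\subseteq X$ we have
\[
X^\circ\subseteq(Z\cup N_H(Z))^\circ\cup(X\setminus Z)^\circ\cup N_H(Z).
\]
So $H$ is an $(\eps,d)$-expander by Lemma \ref{lem:extract}. Moreover, at least $\eps n$ vertices have degree at least $\eps t^2$ in $H$. If $n\le Kq$ we are done. We therefore assume that $n>Kq$, so that $1/m\ll\eps$, and find an even $\tk_t$ in $H$ for a contradiction.

\subsection{Building paths of equal length}\label{sec:rounds}

A \emph{gadget} consists of a $4$-cycle, two consecutive vertices on it called \emph{roots}, and a set of $d$ neighbours of each root, these two sets being disjoint from each other and from the cycle. The roots are joined along the cycle by paths of lengths one and three. Thus a gadget is a small version of the adjusters in \cite{LM2}.

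\begin{claim}\label{cl:gadget}
If $|W|\le\sqrt{\eps nd}$, then $H-W$ contains a gadget.
\end{claim}

\begin{proof}
If at least $\eps n/4$ vertices outside $W$ have at least $\eps t^2/2$ neighbours in $W$, then Lemma \ref{lem:drc}(i) gives a $\tk_t^{(2)}$. So, as $|W|\le\eps n/4$, at least $\eps n/2$ vertices have degree at least $\eps t^2/2$ in $H-W$. Hence $H-W$ has average degree at least $25d$, and has a bipartite subgraph of minimum degree at least $6d$. A balanced subdivision of $K_t$ in a bipartite graph is even. So by Lemma \ref{lem:c4} this subgraph contains a $4$-cycle, which extends greedily to a gadget.
\end{proof}

Let $p=5m^5$ and $\ell=2p^2$. We shall fix at most $5t$ \emph{candidates} for the cores. We then build a family $\cP$ of internally disjoint paths of length $\ell$ between candidates, at most one for each pair, with no candidate as an inner vertex. Let $W$ consist of the candidates and the vertices of $\cP$. Always $|W|\le13t^2\ell$.

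The family grows in rounds. In each round we choose $2t$ \emph{active} candidates, and $2t\ell+1$ \emph{spare} gadgets whose cycles are disjoint from each other and from $W$. One root $z$ of one spare gadget is the \emph{hub}. A \emph{link} is a path of length at most $p-3$ whose interior avoids $W$, the spare cycles and the earlier links of the round.

From each active candidate in turn we grow a path, called an \emph{arm}. While the arm has length less than $\ell/2$, we join its end by a link to either root of an unused spare gadget, other than that of the hub. We then follow three edges of the cycle to the other root. Once the arm has length at least $\ell/2$, we join it by a link to $z$.

Each arm has length between $\ell/2$ and $\ell/2+2p$, and passes through between $p$ and $\ell$ cycles. Two arms whose lengths have equal parity form a path of even length between $\ell$ and $\ell+4p$. We can shorten this path by $2$ in each of at least $2p$ cycles, and so make its length exactly $\ell$.

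Some $t$ arms have lengths of equal parity. If every two of their starting vertices are already joined in $\cP$, we have an even $\tk_t$. Otherwise we add to $\cP$ a path for one new pair, discard the other arms, and start a new round. The process must stop. It therefore suffices to make the choices so that the links always exist.

\subsection{When the expander is not too large}

Suppose that $m\le t^{1/100}$. We have $|W|\le dm^{11}$ in every round. Call a vertex $v$ \emph{robust} in that round if, for every set $S$ with $|S|\le d/m^4$, the ball of radius $2m^5+1$ around $v$ in $H-((W\cup S)\setminus\{v\})$ has more than $n/2$ vertices.

Let $h=m^{15}$. Among any $h$ vertices $v_i$ with pairwise disjoint sets $D_i$ of $d$ neighbours, one is robust. Otherwise take witnessing sets $S_i$, and apply Lemma \ref{lem:grow}(iii) with $F=W\cup\bigcup_iS_i$ for a contradiction.

A \emph{batch} is a family of $2h$ disjoint gadgets. By Claim \ref{cl:gadget}, there is a batch avoiding any given set of at most $2dm^{11}$ vertices. At the start, choose $\lceil2t/h\rceil$ batches, each avoiding the candidates chosen before it, and take one root of each gadget as a candidate. There are at most $5t$ candidates. In every round at least $h$ from each batch are robust, so we can take $2t$ robust candidates to be active. Every batch also contains a gadget with two robust roots. So we can choose the spare gadgets one by one with all their roots robust.

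During the round, the spare cycles and the links cover a set $S$ of at most $11t\ell\le d/m^4$ vertices. The two ends of a required link are robust, so their balls meet. This gives a link of length at most $4m^5+2\le p-3$, as required.

\subsection{When many vertices have large degree}

From now on $m>t^{1/100}$, so that $d\le t^2\le m^{200}$. Let $L$ be the set of vertices with degree greater than $m^{1000}$ in $H$, and let $h=2p^3t^2\le m^{216}$.

Suppose that $|L|\ge h$, and fix $h$ vertices of $L$. We join all pairs of them, one at a time, by internally disjoint paths of length at most $2m^5+2$. At each step we must avoid at most $h^2p\le m^{440}$ vertices, so Lemma \ref{lem:grow}(ii) applies to the neighbourhoods of both ends and gives the path. Colour each pair by the length of its path. Lemma \ref{lem:drc}(ii) gives a monochromatic $\tk_t^{(2)}$, which corresponds to an even $\tk_t$ in $H$.

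\subsection{When few vertices have large degree}

It remains to treat the case $|L|\le m^{216}$. Put $H'=H-L$ and
\[
r_0=\lceil\log t\rceil\ \le\ r_1=\lceil\log^5m\rceil\ \le\ r_2=\lceil\sqrt m\rceil .
\]
A ball of radius $r$ around a $4$-cycle in $H'$ has at most $m^{1000(r+2)}$ vertices, and $m^{O(r_2)}\le\sqrt{\eps nd}$. So Claim \ref{cl:gadget} gives $m^{1000}$ gadgets in $H'$ whose cycles are pairwise at distance more than $2r_2$ in $H'$. We name each gadget by its cycle $C$, and put $Z_C=B^{r_1}_{H'}(C)$ and $O_C=B^{r_2}_{H'}(C)$. The sets $O_C$ are pairwise disjoint.

For distinct $a,b\in L$ and $2\le j\le m$, say that $C$ \emph{supports} $(ab,j)$ if some $a,b$-path of length $j$ has its interior in $O_C$. Let $R_j$ be the graph on $L$ in which $ab$ is an edge if at least $t^2$ gadgets support $(ab,j)$. The edges of a subgraph with at most $t^2$ edges can be realised through different gadgets. Hence $R_j$ has no $\tk_t^{(2)}$, and has no $K_t$ when $j$ is even.

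Discard every gadget that supports some $(ab,j)$ with $ab\notin E(R_j)$. This removes at most $t^2|L|^2m\le m^{633}$ gadgets. Each root $v$ of a remaining gadget has the following properties.
\begin{enumerate}
\item[\bf A1] For $i<r_2$, at most $16(i+1)^3t^2$ vertices of $L$ have a neighbour in $B^i_{H'}(v)$.
\item[\bf A2] There is a set $S_v\not\ni v$, with $|S_v|\le tr_0^2$, meeting every path of length at most $r_0$ from $v$ to $L$.
\end{enumerate}
For {\bf A1}, any two such vertices are adjacent in some $R_j$ with $j\le2i+2$, and Lemma \ref{lem:drc}(ii) applies. For {\bf A2}, take a maximal family of paths from $v$ to $L$ of length at most $r_0$, with interiors outside $L$ and meeting pairwise only in $v$. Fewer than $t$ of them have any given length $j$, as their ends form a clique in $R_{2j}$. Let $S_v$ consist of their vertices other than $v$.

Take one root from each of $2t$ remaining gadgets as the candidates, all of which are always active. Use new spare gadgets in every round. There are at most $2t^2$ rounds, so a fixed family $\mathcal C$ of $m^{320}$ remaining gadgets is enough. Call a link \emph{present} if it lies on a path of $\cP$ or was made in the current round. The present links have at most $m^{212}$ vertices in total.

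Suppose we need a link from a root $u$ of $C$ to a target set $R$ in $C'$. Here $R$ is either both roots of $C'$ or the hub alone. Let $F$ consist of $L$, the cycles in $\mathcal C$, the present links, and the sets $Z_{C''}$ for $C''\in\mathcal C\setminus\{C,C'\}$. Then $W\subseteq F$ and $|F|\le\exp(\log^7m)$. We always choose a \emph{shortest} path from $u$ to $R$ with interior outside $F$. The next claim shows that such a path exists and has length at most $4m^5$.

\begin{claim}
For each $v\in\{u\}\cup R$, the ball of radius $2m^5$ around $v$ in $H-(F\setminus\{v\})$ has more than $n/2$ vertices.
\end{claim}

\begin{proof}
Let $D\in\{C,C'\}$ be the cycle containing $v$. Put $F^*=(F\cup S_v)\setminus\{v\}$ and $Y_i=B^i_{H-F^*}(v)\subseteq B^i_{H'}(v)$. We bound the number of neighbours of $Y_i$ in $F^*$ for $i<r_2$. Those outside $L$ lie in $O_D$, and in $Z_D$ if $i<r_1$.

Let $i<r_1$. A present link $Q$ meeting $Z_D$ has an end in $D$, and there are at most $2t$ such links. When $Q$ was chosen, $v$ was a permitted end for it. Moreover, every vertex of $Z_D$ that was forbidden then is still forbidden. Indeed, if $v$ is a candidate, the other links at $D$ that were present then lay on paths of $\cP$. Otherwise all links at $D$ belong to the current round. So $Y_i\setminus\{v\}$ was available for $Q$. As $Q$ was shortest, only its first $i+2$ vertices, counted from $D$, can have a neighbour in $Y_i$.

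Together with {\bf A1} and {\bf A2}, this gives
\[
|N_H(Y_i)\cap F^*|\le tr_0^2+4+
\begin{cases}
2t(i+2)&\text{if }i<r_0,\\
2t(i+2)+16(i+1)^3t^2&\text{if }r_0\le i<r_1,\\
m^{212}+16(i+1)^3t^2&\text{if }r_1\le i<r_2 .
\end{cases}
\]
The case $i=0$ shows that $|Y_1|\ge d/2$. For $1\le i<r_2$ the bound is at most $\sigma_{i-1}=cd\exp((i-1)^{1/4})$. This holds because $d=\Omega_\eps(t^2)$, $t$ and $r_0$ are large, and $\exp((r_1-1)^{1/4})$ exceeds every fixed power of $m$. By Lemma \ref{lem:grow}(i), applied to $Y_1$, we have $|Y_{r_2}|\ge\exp(m^{1/9})\ge m^3|F^*|$. By Lemma \ref{lem:grow}(ii), $|Y_{r_2+m^5}|>n/2$.
\end{proof}

So the rounds of Section \ref{sec:rounds} can be carried out in this case too. This completes the proof of Lemma \ref{lem:local}. \qed

\section{Constructing balanced clique subdivisions through a small set}\label{sec:cliques}

Lemma \ref{lem:exact}(ii) leaves open one configuration, which need not contain a $\tk_t^{(2)}$. We now deal with it. Let $\gamma=10^{-5}$.

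\begin{lemma}\label{lem:cliques}
There is an absolute constant $\eps_1>0$ such that the following holds whenever $1/t\ll1/k$. Let $C_1,\dots,C_k,X$ be disjoint vertex sets in a graph $G$, with $|X|\le\eps_1kq$. Suppose that for each $i$,
\begin{itemize}
\item $(1-\gamma)q\le|C_i|\le q$, and each vertex of $C_i$ has at most $q/10$ non-neighbours in $C_i$;
\item $G$ contains a perfect matching between $C_i$ and some set $S_i\subseteq X$.
\end{itemize}
Then $G$ contains an even $\tk_t$.
\end{lemma}

\begin{proof}
Call two matched vertices \emph{partners}. A greedy argument gives the following.
\begin{itemize}
\item[$(\dagger)$] Any two vertices of $C_i$ are joined inside $C_i$ by a path of any given length between $2$ and $q/5$, whose interior avoids any given set of at most $q/5$ vertices.
\end{itemize}
Use the notation of Section \ref{sec:pre} with $\eps=1/2$, $d=q$ and $\beta=1$, so that $x/2\le\phi(x)\le x$. Choose absolute constants $\eps_1\ll1/M\ll1/m_1\ll\gamma$. For $Y\subseteq X$ put
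\[
I(Y)=\{i:|S_i\setminus Y|\le\gamma q/\lambda(|Y|)\},\qquad f(Y)=\eps_1q|I(Y)| .
\]
As $f(X)\ge|X|$, there is a minimal nonempty $Y$ with $f(Y)\ge\phi(|Y|)$. Let $n=|Y|$ and $I=I(Y)$. Then $n\ge(1-2\gamma)q$ and $|I|\ge n/(2\eps_1q)\ge200M$.

Let $\Gamma$ be the graph on $Y$ that is the union of cliques on the sets $S_i\cap Y$, $i\in I$. For any $Z\subseteq Y$, each of these cliques lies in $Z\cup N_\Gamma(Z)$ or in $Y\setminus Z$. Hence $f(Y)\le f(Z\cup N_\Gamma(Z))+f(Y\setminus Z)$, and $\Gamma$ is a $(1/2,q)$-expander by Lemma \ref{lem:extract}. Note that $m$ is bounded in terms of $k$.

\medskip\noindent\emph{Case 1: $m\le m_1$.}
We find indices $i_1,\dots,i_t$, none occurring more than $\lceil t/100\rceil$ times, and distinct vertices $x_{ab}\in S_{i_a}\cap S_{i_b}$ for all $a<b$ with $i_a\ne i_b$. Form a bipartite graph by joining $\lfloor t/100\rfloor$ copies of each $i\in I$ to $S_i\cap Y$. A $\tk_t^{(2)}$ with cores among the copies provides what we want.

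If there is none, apply Lemma \ref{lem:twins} with $K=e^{m_1}$ and $\eta=\gamma$. We get a set $Y'$ with $|Y'|\le(1+\gamma)q$, and $100$ indices $i$ with $|S_i\cap Y'|\ge(1-3\gamma)q$. These $100$ sets $S_i$ have at least $(1-400\gamma)q=0.996q$ vertices in common. Use the $100$ indices as equally often as possible. At most $0.99t^2/2\le0.991q$ pairs then need a vertex $x_{ab}$, so we again succeed.

Choose distinct cores $v_a\in C_{i_a}$ that are not partners of any $x_{a'b'}$ with $i_a\in\{i_{a'},i_{b'}\}$. If $i_a\ne i_b$, join $v_a$ to the partner of $x_{ab}$ in $C_{i_a}$ by a path of length two, and do the same for $v_b$. If $i_a=i_b$, join $v_a$ and $v_b$ by a path of length six in $C_{i_a}$. In each $C_i$ we use at most $5t\lceil t/100\rceil\le q/5$ vertices. So $(\dagger)$ yields a $\tk_t^{(6)}$.

\medskip\noindent\emph{Case 2: $m>m_1$.}
Let $Z\subseteq Y$ have size $qm^{20}<n/2$. By minimality $f(Z)<|Z|<f(Y)$, so there is $i\in I\setminus I(Z)$. This index satisfies
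\[
|(S_i\cap Y)\setminus Z|\ge\frac{\gamma q}{\lambda(|Z|)}-\frac{\gamma q}{\lambda(n)}\ge\frac qm .
\]
Put $h=m^{16}$. We can therefore choose $2h$ \emph{home} indices $i\in I$ in turn, so that each $S_i\cap Y$ has at least $q/m$ vertices outside the earlier sets. Choose $\lceil t/h\rceil$ candidates in $C_i$ for each home index $i$.

Let $\ell=16m^5+6$. Take a maximal family $\cP$ of internally disjoint paths of length $\ell$ between candidates, at most one for each pair, with no candidate as an inner vertex. Let $W$ consist of the candidates and the vertices of $\cP$, so $|W|\le5t^2\ell$. Let $F$ be the set of $x\in Y$ that lie in $W$, or have a partner in $W$, or lie in some $S_i$ with $|C_i\cap W|\ge q/10$. Then $|F|\le11|W|\le2qm^{11}$.

Call a home index $i$ \emph{good} if $|B^{2m^5}_{\Gamma-F}((S_i\cap Y)\setminus F)|>n/2$. By Lemma \ref{lem:grow}(iii), any $h$ home indices include a good one. So at least $t$ candidates lie in sets $C_i$ with $i$ good. It suffices to show that any two of them, say $u\in C_i$ and $v\in C_j$, are joined by a path of length $\ell$ with interior outside $W$. They are then joined in $\cP$ by maximality.

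If $i=j$, this follows from $(\dagger)$. Otherwise let $x_0\dots x_r$ be a shortest path from $S_i$ to $S_j$ in $\Gamma-F$, so $0\le r\le4m^5$. Choose $i_a\in I$ with $x_{a-1},x_a\in S_{i_a}$. As the path is shortest, the indices $i,i_1,\dots,i_r,j$ are distinct. Each corresponding set contains fewer than $q/10$ vertices of $W$, and no $x_a$ has a partner in $W$. By $(\dagger)$ we can join
\begin{itemize}
\item $u$ to $x_0$ through $C_i$ by a path of length $\ell-4r-3$;
\item $x_{a-1}$ to $x_a$ through $C_{i_a}$ by a path of length four, for each $a$;
\item $x_r$ to $v$ through $C_j$ by a path of length three.
\end{itemize}
Their union is the required path.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:second}]
For Theorem \ref{thm:main} let $\eps\ll\eps_1,\gamma$. For Theorem \ref{thm:second} assume $\delta<1$ and let $\eps=\delta/20$. Choose $1/t\ll\eta\ll\alpha\ll1/K\ll\eps$. Let $D$ be the minimum degree in the statement, and suppose that the graph has no even $\tk_t$.

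Lemma \ref{lem:local}, with $w\equiv1$ and $\beta=1$, gives a subgraph $G$ of order $n$, with $q\le n\le Kq$, in which a set $U$ of at least $(1-\eps)n$ vertices have degree at least $D$. Take $A_i,Y_i$, $i\le k$, from Lemma \ref{lem:structure}. Then
\[
k(1-\eta)q\le n\qquad\text{and}\qquad k(1+\eta)q\ge\sum_i|A_i|\ge(1-2\eps)n .
\]
It follows that $X=V(G)\setminus\bigcup_iY_i$ has size at most $3\eps n\le6\eps kq$. Also the average of the $|A_i|$ is at least $(1-3\eps)q$. So at least $k/2$ indices $i$ have $|A_i|\ge(1-10\eps)q$. Call these indices \emph{large}. Lemma \ref{lem:exact} applies to $(A_i,Y_i)$ for each large $i$.

Suppose first that $D\ge t^2/2+\delta t$, and fix a large $i$. By Lemma \ref{lem:exact}(i), at least $(1-11\eps)q$ vertices $v\in A_i$ satisfy
\[
|A_i\setminus N(v)|<t/2-\delta t+1/\eta\le(1-\delta)t/2 .
\]
Among them we greedily find a clique of order at least $(1-11\eps)(t-1)/(1-\delta)\ge t$. This proves Theorem \ref{thm:second}.

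Now let $D=q+t-1$, and let $i$ be large. By Lemma \ref{lem:exact}(i), some $v\in A_i$ has $|A_i\setminus N(v)|\le1+1/\eta$. Hence $|A_i\setminus Y_i|\le2\eta q$. Take the vertices $v^*$ given by Lemma \ref{lem:exact}(ii). For every $j$, a vertex of $A_j$ is adjacent to all but at most $\eta q$ vertices of $Y_j$. So $Y_j$ contains at most $3\alpha q$ of the vertices $v^*$, and all but at most $6K\alpha q$ of them lie in $X$.

We can therefore choose a set $C_i$ of $\lceil(1-\gamma)q\rceil$ vertices $v\in A_i\cap Y_i$ with $v^*\in X$. Each vertex of $C_i$ has at most $\eta q$ non-neighbours in $C_i$. The sets $C_i$ are disjoint from each other and from $X$, and there are between $k/2$ and $2K$ of them. As $|X|\le\eps_1(k/2)q$, Lemma \ref{lem:cliques} gives an even $\tk_t$. This contradiction proves Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:avg}]
We may assume that $\eps\le1/4$. Suppose that $G$ has no even $\tk_t$.

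(i) Let $\eta\ll1/K\ll\eps$ and $C=1/\eta$. Apply Lemma \ref{lem:local} with $\eps/2$ in place of $\eps$, with $\beta=\eps$, and with $w$ the indicator function of the vertices of degree at least $q+t+C$. We get a subgraph with at most $Kq$ vertices, at least $\eps q/2$ of which have degree at least $q+t+C$ in it. Lemma \ref{lem:structure} gives a set $A_i$ of at least $\eps q/(8K)$ such vertices. This contradicts Lemma \ref{lem:exact}(i) with $\alpha=\eps/(8K)$.

(ii) Let $D=(1/2+\eps)t^2$. We may assume that $G$ is minimal with average degree at least $D$. Then its minimum degree is at least $D/2$, and every subgraph has a vertex of degree at most $D+1$. So we can orient $G$ with all out-degrees $d^+(v)$ at most $D+1$.

Apply Lemma \ref{lem:local} with $\eps/10$, $w(v)=d^+(v)/(D+1)$ and $\beta=D/(2D+2)$. The resulting set $X$ has $|X|\le Kq$ and spans at least $(D+1)w(X^\circ)$ edges. So $G[X]$ has average degree at least $(1/2+\eps/2)t^2$. Hence at least $\eps t^2/4\ge\eps|X|/(2K)$ of its vertices have degree at least $(1/2+\eps/4)t^2$. This contradicts (i), applied to $G[X]$ with $\eps/(2K)$.
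\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $r=\lfloor t/2\rfloor$ and $s=q+t-1$. Take cliques $Q_1,\dots,Q_r,Q_1',\dots,Q_r'$ of order $s$. For all $a,b$ let $Q_a$ and $Q_b'$ have one \emph{shared} vertex, a different one for each pair, and let there be no other intersections. The union has average degree $s(s-1)/(s-r/2)\ge s-1+r/2$.

Suppose it contains a $\tk_t^{(\ell)}$. Two non-adjacent vertices $u,v$ are separated by the shared neighbours of $u$, of which there are at most $2r-2\le t-2$. Any two cores are joined by $t-1$ internally disjoint paths, so the cores are pairwise adjacent. A vertex outside one of the $2r$ cliques has at most one neighbour in it. Hence all the cores lie in one clique $Q$.

If $\ell=2$, the whole subdivision lies in $Q$, which is too small. Let $\ell\ge3$. A path of the subdivision that leaves $Q$ either has two shared ends or has a shared inner vertex in $Q$. There are at most $\binom r2+r\le q/2$ such paths. So $Q$ contains at least $t+2(q/2)>s$ vertices of the subdivision, a contradiction. This proves the first statement.

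For the second, replace each of the $2r$ cliques by a balanced complete $(t-1)$-partite graph on the same vertices. This also destroys every $K_t$. The average degree is at least $(\lfloor t^2/2\rfloor-2)s/(s-r/2)=t^2/2+t/4-O(1)$.
\end{proof}

\end{document}
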